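# Constant-factor approximability of Min CSPs: a dichotomy via fixed points of finite simple groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, assuming the Unique Games Conjecture, which finite-domain Min CSPs have a constant-factor approximation algorithm. They are those whose algebra has a near-unanimity term and has no subquotient on which a finite simple group acts without a fixed point. The algorithm is deterministic and unconditional, and the criterion is decidable. We also answer a question of Carvalho and Krokhin and prove a conjecture of Brady and Mui. In particular, it is decidable whether the basic linear program solves a given CSP.

## 1. Introduction

Let Γ be a finite set of relations on a finite domain. An instance of Min CSP(Γ) is a list of positively weighted constraints with relations from Γ. The goal is to minimise the weight of the violated constraints.

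The *basic linear program* (BLP) chooses a distribution on values for each variable and a distribution on tuples for each constraint, with matching marginals. It minimises the weighted probability of violation.

For which Γ is there a constant-factor approximation algorithm? Equivalently, which CSPs are robustly solvable with linear loss? This problem was posed by Dalmau and Krokhin [10].

### Previous results

The Boolean case was classified in [17, 10], under the Unique Games Conjecture (UGC). For languages containing equality, Ene, Vondrák and Wu [13] showed that an infinite BLP integrality gap makes constant-factor approximation NP-hard under the UGC.

The best general results are due to Dalmau, Krokhin and Manokaran [11]. For languages containing equality, they proved that a near-unanimity polymorphism of the core is necessary unless P = NP. They also characterised a finite gap by the existence of Lipschitz distributions on symmetric polymorphisms of every arity. That condition was not known to be decidable or to yield an efficient rounding. Their algorithms cover languages preserved by x∩(y∪z) on a lattice of sets, and one further language. They conjectured that adding equality never affects constant-factor approximability.

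Near-unanimity alone gives polynomial loss [9]. Under the UGC, adding equality changes the loss at most polynomially [7]. Kozik and Živný [18] recently classified a different problem, with hard constraints and unary costs, in the presence of a conservative majority polymorphism.

Even the case of LP value zero had an open problem. The BLP decides CSP(Γ) exactly when Γ has symmetric polymorphisms of all arities [19]. Carvalho and Krokhin [8] asked whether this is decidable, and whether failure is always witnessed by automorphisms of a subquotient with no common fixed point. Brady and Mui [6] conjectured that arities up to the domain size suffice, and proved this for domains of size at most 4.

### New results

An operation is *symmetric* if it is invariant under all permutations of its arguments. An operation of arity at least 3 is *near-unanimity* if it returns x whenever all but at most one of its arguments equal x. Write HS(**A**) for the class of quotients of subalgebras of **A**. Consider two conditions on a finite idempotent algebra **A**.

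- **(NU)** **A** has a near-unanimity term.
- **(FP)** Every action of a finite simple group by automorphisms on a member of HS(**A**) has a fixed point.

**Theorem 1.** Let **A** be the algebra of idempotent polymorphisms of the core of Γ.

1. If (NU) and (FP) hold, then Min CSP(Γ) has a deterministic polynomial-time constant-factor approximation algorithm, and its BLP gap is finite.
2. Otherwise, assuming the UGC, it is NP-hard to approximate Min CSP(Γ) within any constant factor.
3. If Γ contains equality, its BLP gap is finite if and only if (NU) and (FP) hold.
4. It is decidable, given Γ, whether (NU) and (FP) hold.

Only part 2 uses the UGC. (A proof of the UGC has been announced, as reported in [18]; we keep it as a hypothesis.) Adding equality does not change **A**, so the equality conjecture of [11] follows under the UGC. By [11], a finite-valued CSP is constant-factor approximable exactly when the Min CSP of the zero sets of its cost functions is. So Theorem 1 classifies these problems too.

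**Theorem 2.** For a finite idempotent algebra **A**, the following are equivalent:

- (a) **A** has symmetric terms of all arities;
- (b) **A** has symmetric terms of all arities at most |A|;
- (c) **A** satisfies (FP).

The Brady–Mui conjecture reduces to the idempotent case [6], so it follows. So does decidability of solvability by the BLP. Since finite simple groups are 2-generated, two automorphisms suffice as a witness, as asked in [8].

We build on two ideas from Meyer and Starke [20]. First, a missing symmetric operation gives a fixed-point-free group action (see also [8]), which can be minimised down to an action of a simple group. In Section 2 we minimise the algebra as well. Second, a symmetric operation of arity N! symmetrises an N-ary operation. In Section 3 this gives an extension theorem for partial LP roundings, from which Sections 4 and 5 build the algorithm.

## 2. Proof of Theorem 2

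We use three known facts. A variety is SD(∧) if its congruence lattices satisfy: α∧β = α∧γ implies α∧β = α∧(β∨γ).

**(F1)** If a finite idempotent algebra **A** does not generate an SD(∧) variety, then some nontrivial **B** ∈ HS(**A**) carries an abelian group structure for which {(x,y,z) : x+y=z} is a subuniverse of **B**³ (see [8, §3]). An SD(∧) variety has no nontrivial finite abelian algebra [15, Ch. 9].

**(F2)** (Szendrei [22].) A finite simple algebra with surjective basic operations and no proper subalgebras is quasiprimal, affine, or term equivalent to a matrix power of a unary algebra. In the first case it has a Maltsev term. In the other two it is abelian.

**(F3)** A finite simple nonabelian algebra has a two-element subset onto which every pair of distinct elements is mapped by some unary polynomial [15, Chs. 2, 4, 5].

Clearly (a) implies (b). Under (b), applying a symmetric term to a list of all elements of **B** ∈ HS(**A**) gives a point fixed by every automorphism. So (b) implies (c).

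Assume (c). Then every finite group G acting on a member of HS(**A**) has a fixed point. This follows by induction on |G|, as in [20]: if G has a proper nontrivial normal subgroup G₀, then G/G₀ acts on the nonempty subalgebra of points fixed by G₀. In the situation of (F1), the translations would be automorphisms with no common fixed point. Hence the variety 𝒱 generated by **A** is SD(∧).

Suppose **A** has no symmetric term of arity n. Then Sₙ acts without a fixed point on the free algebra of 𝒱 with n generators, which is finite. Choose a smallest **B** ∈ 𝒱 having a group G of automorphisms with no fixed point. We show that **B** ∈ HS(**A**), a contradiction.

Let **B**⁺ be **B** with the elements of G added as unary operations. By minimality, it has no proper subalgebra. It is simple, because G would fix a class of any nontrivial proper congruence, and that class would be a proper subalgebra. Its basic operations are surjective, and its reduct **B** is nonabelian. By (F2), **B**⁺ has a Maltsev term p. Reflexive compatible binary relations are then congruences, so:

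> (†) Every reflexive G-invariant subuniverse of **B**² is equality or B².

*Step 1: **B** is simple.* Let θ₁,…,θₙ be the distinct G-images of a maximal congruence of **B**. Their meet is 0, so **B** is a subdirect product of the algebras **B**/θᵢ.

Let α be a minimal nonzero congruence. If α∧θᵢ = α∧θⱼ = 0 with i ≠ j, then α = α∧(θᵢ∨θⱼ) = 0. So α lies below all but one θᵢ. Hence two elements of B differ in exactly one coordinate.

Consider the pairs (b,b′) ∈ B² such that every tuple agreeing with b or b′ in each coordinate lies in B. They form a reflexive G-invariant subuniverse, and we have just seen that it is not equality. By (†) it is B². Thus B is the full product.

If n > 1, then by minimality the stabiliser of θ₁ fixes a θ₁-class. The G-images of this class comprise exactly one class of each θᵢ. Their intersection is a single point, fixed by G. So n = 1, and **B** is simple.

*Step 2: **B** ∈ HS(**A**).* Take a surjective homomorphism φ from some **C** ≤ **A**ⁿ onto **B**, with n minimal, and suppose n ≥ 2. Let Rⱼ ≤ **B**ʲ consist of the tuples (φ(c₁),…,φ(cⱼ)) where c₁,…,cⱼ ∈ C have the same first coordinate. Let Sⱼ be the intersection of the G-images of Rⱼ.

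The relation R₂ is not equality, since otherwise φ would factor through the first coordinate. Its G-images are reflexive and symmetric subuniverses, so they all contain the pair given by (F3). By (†), S₂ = B².

Suppose j ≥ 3 and Sⱼ₋₁ = Bʲ⁻¹. Then Sⱼ contains all tuples with a repeated entry. It is closed under p, so it contains

p((a,a,c,ē), (a,a,a,ē), (a,b,a,ē)) = (a,b,c,ē).

Thus Sⱼ = Bʲ for all j. Taking j = |B|, some fibre of the first projection of **C** maps onto **B**. By idempotence this fibre is a subalgebra, and it embeds in **A**ⁿ⁻¹. This contradicts the choice of n. ∎

## 3. Extending partial roundings

In Sections 3–5, **A** is a finite idempotent algebra with symmetric terms of all arities and a k-ary near-unanimity term g. Put r = k−1 ≥ 2.

We use the Baker–Pixley theorem [1] in two forms. A subuniverse of a finite power of **A** is determined by its projections to r coordinates. A partial operation that preserves all subuniverses of **A**ʳ extends to a term operation.

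Let Δ ⊂ ℝ^A be the simplex of distributions on A. All distances use the maximum norm. Put Xₘ = Δ × Aᵐ. For R ≤ **A**ʳ, call an r-tuple of points (μᵢ,αᵢ) ∈ Xₘ *R-feasible* if:

- μ₁,…,μᵣ are the marginals of a distribution on R; and
- (α₁(j),…,αᵣ(j)) ∈ R for each j ∈ [m].

A *partial rounding* is a partial map Xₘ → A that sends every R-feasible tuple in its domain into R, for all R ≤ **A**ʳ. A *rounding* is a total one. If F is a rounding on Xₘ₊ₙ and y₁,…,yₙ are roundings on Xₘ, then x ↦ F(x,y₁(x),…,yₙ(x)) is a rounding.

When we define a partial map by several rules, we check preservation for every choice of rules. Taking R = {a : a₁=a₂} then shows that the rules agree where they overlap.

**Lemma 3.** Every partial rounding f extends to a rounding.

*Proof.* By compactness, it suffices to find, on each finite S ⊂ Xₘ, a partial rounding that agrees with f where f is defined. The feasibility conditions are rational polytopes. So we may move the distributions in S to distinct rational points without changing which tuples are feasible. Choose a common denominator N for these distributions and for a witnessing distribution of each feasible tuple.

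For u ∈ Aᴺ, let μ(u) be its empirical distribution. Consider the partial operation (u,α) ↦ f(μ(u),α), defined when (μ(u),α) ∈ S ∩ dom f. It preserves all subuniverses of **A**ʳ, so it extends to a term.

Apply a symmetric term of arity N! to the N! versions of this term obtained by permuting u. The result is symmetric in u and, by idempotence, still extends the partial operation. It therefore defines a map on S. This map is a partial rounding, because each R-feasible tuple in S is represented by a matrix with N+m columns, all in R. ∎

A set is *semilinear* if it is a finite Boolean combination of rational linear inequalities. Elements of finite sets are coded by integers. First-order definitions preserve semilinearity, by quantifier elimination for (ℝ,+,<,1). A family of sets or maps is semilinear if it is jointly semilinear in the parameters and the arguments.

The next lemma is a case of the order-extension theorem of Ramakrishnan and Steinhorn [21].

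**Lemma 4.** For a semilinear family of sets Sₐ ⊆ ℝⁿ, there is a semilinear total preorder ≼ on the indices such that Sₐ ⊆ S_b implies a ≼ b, and a, b are equivalent exactly when Sₐ = S_b.

*Proof.* The case n = 0 is clear. For n > 0, order all fibres S_{a,t} over the first coordinate by induction. Given a and b, the line splits into finitely many points and intervals on which the comparison of S_{a,t} with S_{b,t} is constant. Compare a and b on the leftmost piece where the fibres differ. This lexicographic comparison is first-order definable and has the stated properties. ∎

**Lemma 5.** Every semilinear family (f_τ), τ ∈ ℝᵖ, of partial roundings on X = Xₘ extends to a semilinear family of roundings.

*Proof.* All definitions below are uniform in τ, which we suppress. Call a nonempty, topologically closed subuniverse 𝓡 of **A**^X *definable* if, for each n, the set of pairs (x̄,h(x̄)) with x̄ ∈ Xⁿ and h ∈ 𝓡 is semilinear.

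The set of roundings extending f is definable. Indeed, by Lemma 3, one of them sends x̄ to ā exactly when adding these values to f gives a partial rounding. This is a first-order condition.

Given a definable 𝓡, put Dₓ = {h(x) : h ∈ 𝓡}. Fix a subuniverse D with |D| ≥ 2, and let V = {x : Dₓ = D}. We construct a definable 𝓡′ ⊆ 𝓡 in which Dₓ is smaller for every x ∈ V. Doing this for all D, in order of decreasing size, leaves a single map, which is semilinear.

The argument uses absorption in the style of [3]. Say that I ⊆ [k] *decides* C ⊆ D if g(a₁,…,a_k) ∈ C whenever all aᵢ ∈ D and aᵢ ∈ C for i ∈ I. A *literal* is a nonempty proper subuniverse of D that is decided by every set of size k−1. Singletons are literals, and the empty set decides no literal. Choose I of minimum size deciding some literal. Let 𝒞 be the set of literals that I decides.

For x ∈ V and C ∈ 𝒞, put H(x,C) = {h ∈ 𝓡 : h(x) ∈ C}.

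*Claim.* Suppose that H(x₁,C₁) ∩ … ∩ H(xₙ,Cₙ) is nonempty and that its projection to x ∈ V is not D. Then H(xⱼ,Cⱼ) ⊆ H(x,C′) for some j and some C′ ∈ 𝒞.

To prove this, pass to a minimal subcollection of the n conditions whose projection C′ is not D. Any set deciding all the Cⱼ also decides C′: lift the inputs of g to members of 𝓡, choosing lifts that satisfy all conditions for the inputs in C′. Hence C′ ∈ 𝒞.

Suppose the subcollection has at least two conditions. Fix i ∈ I, and take a₁,…,a_k ∈ D with a_l ∈ C′ for l ∈ I∖{i}. By minimality, there are h_l ∈ 𝓡 with h_l(x) = a_l such that:

- for l ∈ I∖{i}, h_l satisfies all the conditions;
- hᵢ satisfies all except possibly the first;
- for l ∉ I, h_l satisfies all except possibly the second.

Then g(h₁,…,h_k) satisfies the first condition because [k]∖{i} decides C₁. It satisfies the second because I decides C₂, and it clearly satisfies the rest. Thus I∖{i} decides C′, contrary to the choice of I. This proves the claim.

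Inclusion of the sets H(x,C) is a semilinear preorder on V × 𝒞. Apply Lemma 4 to its principal down-sets. This gives a semilinear total preorder ≼ extending inclusion, in which equivalent pairs have equal sets H. For x ∈ V, let Cₓ be the literal that maximises (x,C). It is unique, since Dₓ = D. Define

𝓡′ = {h ∈ 𝓡 : h(x) ∈ Cₓ for all x ∈ V}.

To show that 𝓡′ is nonempty, it suffices by compactness to impose finitely many of these conditions. Impose them in decreasing ≼-order. When we reach x, either the current projection to x is D and we can proceed, or the claim gives an earlier point x′ and C′ ∈ 𝒞 with

(x′,C_{x′}) ≼ (x,C′) ≼ (x,Cₓ) ≼ (x′,C_{x′}).

In the second case H(x,Cₓ) = H(x′,C_{x′}), so the new condition already holds.

Finally, 𝓡′ is definable. Some h ∈ 𝓡′ sends x̄ to ā if and only if, for every r points of V, some h ∈ 𝓡 sends x̄ to ā and satisfies the conditions at those points. To see this for a finite set of at least k conditions, use induction and apply g to k maps that each omit a different condition. Then use compactness. The criterion is first-order. ∎

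## 4. A term with few pivotal inputs

**Lemma 6.** There are terms t(x₁,…,x_q) and K₁,…,K_q such that Kᵢ(x,y,x) = x and the following holds for all c,d ∈ A. With aᵢ = t(d,…,d,c,…,c), where d occurs i times,

Kᵢ(aᵢ₋₁,aᵢ₋₁,aᵢ) = aᵢ₋₁ and Kᵢ(aᵢ₋₁,aᵢ,aᵢ) = aᵢ.

*Proof.* Work in the finite free algebra on generators c, d. A term K with K(x,y,x) = x acts on pairs by

π_K(a,b) = (K(a,a,b), K(a,b,b)).

These maps are closed under composition, since π_{K′}∘π_K is induced by K′(K(x,x,z),K(x,y,z),K(x,z,z)). Call a pair *recurrent* if some π_K fixes it. We need all steps (aᵢ₋₁,aᵢ) to be recurrent.

Start with t = x₁. If step i is not recurrent, replace xᵢ by k consecutive new variables. Replace t by g(t₁,…,t_k), where tⱼ is t with the j-th new variable in place of xᵢ. The other steps are unchanged. Step i is replaced by its k images under the maps induced by the terms g(z,…,z,y,x,…,x).

No pair can repeat along a line of descent, since it would be recurrent and would not have been split. So the process terminates. ∎

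**Lemma 7.** Let e ≥ 1 and E = re+1. Order J = [q] × {−E,…,E} lexicographically. There is a term T(z,y), with z ∈ A^J and y ∈ A^q, such that for all c,d ∈ A:

- **(T1)** If all but at most e entries of z equal c, then T(z,y) = c.
- **(T2)** If z is d on its first i blocks and c on the others, where 0 ≤ i ≤ q, then T(z,y) = aᵢ.
- **(T3)** Suppose z is d before position (i,j) and c after it. If j = 0, then T(z,y) = Kᵢ(aᵢ₋₁,yᵢ,aᵢ). If j < 0 and yᵢ = aᵢ₋₁, or if j > 0 and yᵢ = aᵢ, then T(z,y) = yᵢ.

*Proof.* By Baker–Pixley, it suffices to find a term that takes the prescribed values on any r of these inputs. Each input has at most e exceptional positions: the dissenting entries in (T1), or the position (i,j) in (T3). So in each block i we can choose positions (i,jᵢ⁻) and (i,jᵢ⁺), with jᵢ⁻ < 0 < jᵢ⁺, that are exceptional for none of the r inputs. Call the corresponding variables zᵢ⁻ and zᵢ⁺.

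Put T₀ = t, and define

Tᵢ(xᵢ₊₁,…,x_q) = Kᵢ( Tᵢ₋₁(zᵢ⁺,xᵢ₊₁,…,x_q), yᵢ, Tᵢ₋₁(zᵢ⁻,xᵢ₊₁,…,x_q) ).

Then T_q is a term in z and y. Whenever zᵢ⁻ = zᵢ⁺, the operation Kᵢ returns its common outer argument.

If this happens for all i, then T_q = t(z₁⁺,…,z_q⁺), which is the prescribed value. Otherwise the input is of type (T3) with jᵢ⁻ < j < jᵢ⁺, and T_q = Kᵢ(aᵢ₋₁,yᵢ,aᵢ). By Lemma 6, this is again the prescribed value. ∎

## 5. Lipschitz rounding

Write B(μ,ε) for the closed ε-ball around μ in Δ.

**Theorem 8.** There is a constant C such that, for every ε = 1/N with N a positive integer, there is a list of N^{|A|+1} roundings Δ → A with the following properties.

- For each μ ∈ Δ, at most a fraction Cε of them are nonconstant on B(μ,ε).
- Each can be evaluated at a rational point in time polynomial in N and the size of the point.

A semilinear rounding changes value only across finitely many hyperplanes. Those that depend on a parameter can be shifted at random. The others will be thickened, at every scale. Thickening creates new hyperplanes, but a dimension count ends the recursion after |A|+1 rounds. Lemma 7 prevents the losses from accumulating over the scales.

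### 5.1 Thickening a family

Let f = (f_τ), τ ∈ ℝᵖ, be a semilinear family of roundings on Xₘ. Choose finitely many rational linear forms

ψ(μ,τ) = ℓ(μ) + λ(τ)

whose signs, together with α, determine f_τ(μ,α). Constant terms are absorbed in ℓ, since μ sums to 1. Call ψ *fixed* if λ = 0, and *moving* otherwise.

Choose a rational vector v with ‖v‖ ≤ 1 and λ(v) ≠ 0 for all moving forms. Rescale these forms so that λ(v) = −1. Let b ≥ 1 bound their number, and let κ bound their Lipschitz constants. Take E, J and T from Lemma 7 with e = rb.

Choose a rational γ > 0 so small that β = γ/(4E) satisfies

(1) (q+2+2κ)γ² < β/3.

For (i,j) ∈ J, put o_{(i,j)} = i + jβ. These offsets lie in (0,q+1), increase along J, and are at least β apart.

For 0 < η ≤ 1, define

S_η(μ) = {μ′ ∈ B(μ,η) : ℓ(μ′) = 0 for every fixed form ℓ with |ℓ(μ)| ≤ δη}.

Here the rational constant δ > 0 is chosen so that:

> If (μ₁,…,μᵣ) is R-feasible, then some R-feasible tuple lies in S_η(μ₁) × … × S_η(μᵣ).

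Such a δ exists because there are only finitely many choices of R and of a system of equations ℓ(μᵢ) = 0. If the system has a solution in the polytope of R-feasible tuples, Hoffman's bound [16] says that a point of the polytope is within a constant times its largest violation of such a solution. If it has none, the largest violation is bounded away from zero on the polytope, by compactness.

In particular, S_η(μ) is nonempty. Define the partial map f_τ^η by setting f_τ^η(μ,α) = a when f_τ(·,α) is constantly a on S_η(μ). By the choice of δ, this is a partial rounding.

Now let 0 < σ ≤ 1 and x ∈ Xₘ. For j ∈ J, put

ẑⱼ(x) = f^{γ²σ}_{τ+oⱼσv}(x),

which may be undefined.

**Lemma 9.** There is a semilinear family f⁺ of roundings on Xₘ × A^J × A^q, with parameter (τ,σ) ∈ ℝᵖ⁺¹, such that for 0 < σ ≤ 1:

- **(R1)** f⁺(x,z,y) = a if ẑⱼ(x) = a for all j;
- **(R2)** f⁺(x,z,y) = T(z,y) if ẑⱼ(x) is defined and equals zⱼ for all but at most b indices j.

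*Proof.* The rules are semilinear. By Lemma 5, it suffices to show that they define a partial rounding. Take an R-feasible tuple of r points, each subject to one of the rules, and view the points as rows.

For all but at most rb = e indices j, the value ẑⱼ is defined in every row and equals zⱼ in every (R2)-row. For these j, replace the column zⱼ by the column ẑⱼ, which also lies in R. Applying T to all the columns gives a tuple in R. The (R2)-rows are unchanged, and the (R1)-rows receive their prescribed values by (T1). ∎

### 5.2 The induction

Let f⁽⁰⁾ be a semilinear rounding on Δ, obtained from Lemma 5 and the empty map. Put f⁽ⁿ⁺¹⁾ = (f⁽ⁿ⁾)⁺ for 0 ≤ n ≤ |A|. Let ℋ be the finite set of all fixed forms used in these steps.

For a constant M ≥ 1, let Wₙ(ρ) be the set of μ ∈ Δ for which there are ℓ₁,…,ℓₙ ∈ ℋ with

|ℓⱼ(μ)| ≥ M|ℓⱼ₊₁(μ)| for j < n, and |ℓₙ(μ)| ≥ ρ.

Put W₀(ρ) = Δ. Any |A|+1 forms on ℝ^A are linearly dependent. Fix one dependence for each such sequence from ℋ. If M is large, the inequalities above would make the first term with nonzero coefficient exceed the sum of the others. We can therefore fix M so that W_{|A|+1}(ρ) is empty for all ρ > 0.

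**Proposition 10.** For 0 ≤ n ≤ |A|+1 there is a constant Cₙ with the following property. For every parameter τ of f⁽ⁿ⁾, every ρ ∈ (0,1] and every ε = 1/N, there is a random rounding F such that:

- **(a)** F(μ,α) = a whenever f⁽ⁿ⁾_{τ′}(μ′,α) = a for all (μ′,τ′) within ρ of (μ,τ);
- **(b)** for every μ ∈ Wₙ(ρ) and every α, the probability that F(·,α) is nonconstant on B(μ,ε) is at most Cₙε/ρ.

*Proof.* We use downward induction on n. For n = |A|+1, take F = f⁽ⁿ⁾_τ. Otherwise write f = f⁽ⁿ⁾ and use the notation of Section 5.1. Let Q be an integer that is sufficiently large in terms of the forms of f and of q, γ and δ. Implied constants below do not depend on τ, ρ, ε, μ or α.

**Construction.** Put σ₀ = ρ/(MQ) and s₀ = uσ₀/N, where u is uniform in [N]. We build a tree whose nodes have a *position* s and a *scale* σ. The root is (s₀,σ₀). A node other than the root is a leaf if σ ≤ ε. Every other node (s,σ) has the following children:

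- the *gates* (s+oⱼσ, γ²σ), for j ∈ J;
- the *main children* (s+i(1−γ)σ, γσ), for i ∈ [q].

Call s+iσ the *i-th centre* of the node (s,σ). A node and its i-th main child have the same i-th centre.

Attach a rounding Y to each node. At a leaf, Y = f_τ. At any other node,

Y_{s,σ}(x) = F_{s,σ}(x, z(x), y(x)).

Here z and y list the roundings of the gates and of the main children. The map F_{s,σ} is the random rounding given by induction for f⁺, with parameter (τ+sv,σ), radius σ/Q in place of ρ, and the same ε. All the F_{s,σ} use the same random numbers, which are independent of u. Let F be the rounding at the root.

**Proof of (a).** At points and parameters within σ₀/Q of (μ,τ+s₀v,σ₀), rule (R1) consults f only within O(qσ₀) of (μ,τ). For large Q this distance is at most ρ. So (R1) gives the value a throughout that neighbourhood, for all z and y. Property (a) of F_{s₀,σ₀} finishes the proof.

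**Proof of (b).** We may assume ε < σ₀, since otherwise the bound is trivial. Fix μ ∈ Wₙ(ρ) and α, and put U = B(μ,ε) × {α}. Call a node *active* if its rounding is nonconstant on U.

The *walls* are the numbers w_ψ = ψ(μ,τ) for the moving forms ψ. Thus ψ(μ,τ+sv) = w_ψ − s. Call a scale σ:

- *clear* if ε < σ/Q and no fixed form of f has |ℓ(μ)| ∈ [σ/Q, Qσ];
- *quiet* if it is clear and no distance between two walls lies in [σ/Q, Qσ].

Every scale in the tree has the form γʰσ₀ and is at least γ²ε. Hence only O(1) of them are not quiet. Which scales are quiet does not depend on the random numbers.

For a clear scale σ, let φ(s) be the value of f at α and the following sign pattern, when that pattern occurs. Fixed forms with |ℓ(μ)| < σ/Q are zero. The other fixed forms have their sign at μ. Each moving form ψ has the sign of w_ψ − s.

**Claim 1.** Let σ be clear, and consider a node of scale σ′ ∈ {σ,γσ}. Each of its gates whose position sⱼ is at least βσ′/3 from all walls is constantly φ(sⱼ) on U. The rounding of the node equals T(z,y) on U.

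*Proof.* Let σ̃ ∈ {σ,γσ,γ²σ,γ³σ}, and let s̃ be at least βσ̃/3 from all walls. For large Q we have

(2) f^{γ²σ″}_{τ″}(μ″,α) = φ(s̃)

whenever (μ″,τ″,σ″) is within (q+3)σ/Q of (μ,τ+s̃v,σ̃). Indeed, the small fixed forms have size O(σ/Q) ≤ δγ²σ″ at μ″, so they vanish on S_{γ²σ″}(μ″). The other fixed forms exceed Qσ in size at μ, so they keep their signs on this set. Each moving form differs there from w_ψ − s̃ by at most 2κγ²σ̃. By (1), it also keeps its sign.

For large Q we have γ³σ > ε, so nodes at these four scales are not leaves.

Consider a gate as in the claim. Its scale is γ²σ′, and its own gates lie within (q+1)γ²σ′ of sⱼ. By (1), they are at least βγ²σ′/3 from every wall, on the same side as sⱼ. By (2), rule (R1) gives φ(sⱼ) on the whole neighbourhood required by property (a) at level n+1, for every point of U. This proves the first assertion.

Each wall is within βσ′/3 of at most one gate of the node. So the first assertion and (2) verify the hypothesis of (R2), again on the whole required neighbourhood. Property (a) at level n+1 gives the second assertion. ∎

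**Claim 2.** Let (s,σ) be active, with σ quiet. Then, for some i, a wall lies within βσ/2 of its i-th centre, and its i-th main child is active.

*Proof.* The gates of the node and of its main children lie in [s, s+(q+1)σ]. There is a wall w in [s−σ, s+(q+2)σ]. Otherwise all gates of the node would have the same constant value, and the node would be inactive by Claim 1 and (T1).

Every other wall is within σ/Q of w or farther than Qσ from it. So Claim 1 gives c,d ∈ A with the following property, for our node and for each of its main children. If that node has scale σ′, then its gates at least βσ′/2 to the left of w are constantly d. Its gates at least βσ′/2 to the right of w are constantly c.

If none of that node's gates is within βσ′/2 of w, then (T2) applies. Its rounding is then constantly a_h, where h is the number of its centres to the left of w. This holds in particular when w is at least γσ′/2 from all its centres.

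Since (s,σ) is active, one of its gates (i,j) is therefore within βσ/2 of w. The earlier gates equal d and the later ones equal c.

Suppose j ≠ 0. Then w − (s+iσ) has the sign of j, and its absolute value lies in [βσ/2, γσ/2]. The centres of the i-th main child are s+iσ+(i′−i)γσ for i′ ∈ [q]. They are all at least γ²σ/2 from w. Hence yᵢ is constantly aᵢ₋₁ if j < 0, and constantly aᵢ if j > 0. By (T3), the node is inactive, a contradiction.

So j = 0, and the node's rounding is Kᵢ(aᵢ₋₁,yᵢ,aᵢ) on U. Thus yᵢ is nonconstant on U. ∎

Suppose the child in Claim 2 also has a quiet scale, and Claim 2 gives it the index i′. The two walls found are at most (q+1)σ apart. Since σ is quiet, they are less than σ/Q apart. Hence |i′−i|γσ ≤ βσ + σ/Q < γσ, and so **i′ = i**.

Now suppose the root is active. Descend through active nodes as follows. At a quiet node, take the child given by Claim 2. At any other node, take any active child, and stop if there is none.

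Label each step by the type and index of the child taken. We have just shown that each label repeats the previous one, except possibly at the root, at nodes that are not quiet, and at their children. The path also ends at a scale that is not quiet. So its label sequence belongs to a set of O(1) sequences that does not depend on the random numbers.

Fix one such sequence, and let σ be its final scale. If the descent follows it and stops there, two events occur.

*First, the last quiet node on the path, if there is one, is within O(σ) of a wall.* This follows from Claim 2, since that node is only O(1) steps from the end. Its position is s₀ plus a deterministic offset. So this event depends only on u and has probability O(σ/σ₀ + 1/N), which is O(σ/σ₀) because σ ≥ γ²ε. If the path has no quiet node, it has bounded length. Then σ/σ₀ is bounded below, and the same bound holds trivially.

*Second, the final node is active and has no active child.* Conditional on u, this has probability O(ε/σ). There are three cases.

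- If ε ≥ σ/Q, the bound is trivial.
- If σ is clear, the event is impossible by Claim 1.
- Otherwise some fixed form satisfies σ/Q ≤ |ℓ(μ)| ≤ Qσ ≤ ρ/M. Then μ ∈ Wₙ₊₁(σ/Q). The event forces F_{s,σ}(·,α,z,y) to be nonconstant on B(μ,ε) for one of the O(1) constant vectors (z,y). Property (b) at level n+1 gives the bound.

Multiplying the two bounds and summing over the O(1) sequences gives O(ε/σ₀) = O(ε/ρ). ∎

*Proof of Theorem 8.* Apply Proposition 10 with n = 0 and ρ = 1. The construction uses one random number in [N] at each of |A|+1 levels. Each tree has bounded degree and depth O(log N), and the trees are nested to bounded depth. All parameters are rationals with O(log N) bits. So an evaluation consists of polynomially many evaluations of fixed semilinear maps. ∎

## 6. Proof of Theorem 1

A retraction onto the core preserves both the optimum and the BLP optimum, and does not increase the cost of any assignment. So assume that Γ is a core, with domain A.

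### Part 1: the algorithm

By Theorem 2, **A** has symmetric terms of all arities, so Theorem 8 applies. Solve the BLP. For a rounding F from the list, give each variable the value of F at its distribution.

Consider a constraint with relation R and variable distributions μ₁,…,μₙ. Suppose its LP distribution has mass ξ outside R. If R is nonempty, move this mass into R. The new marginals νᵢ satisfy ‖νᵢ−μᵢ‖ ≤ ξ. Since R is determined by its projections to r coordinates, (F(ν₁),…,F(νₙ)) ∈ R.

Join μᵢ to νᵢ by ⌈ξ/ε⌉ steps of length at most ε. This shows that a uniformly random F violates the constraint with probability at most nCε⌈ξ/ε⌉. For empty R we have ξ = 1, and the same bound holds if we take C ≥ 1.

So, for a constant C′ ≥ 1, the best F in the list has cost at most

C′(LP + εW),

where W is the total weight. Letting ε → 0 shows that the gap is at most C′.

If LP = 0, every F satisfies all constraints. Otherwise, suppose there are m constraints. Try each possible value ω of the largest weight violated by a fixed optimal assignment. For the correct value, ω ≤ OPT ≤ mω.

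Cap all weights at 3C′mω, solve the capped BLP, and take N = ⌈3C′m²⌉. Then εW ≤ ω, so the best F has capped cost at most 2C′·OPT. This is below the cap, so F violates no capped constraint, and its true cost is the same. The whole procedure takes deterministic polynomial time.

### Part 2: hardness

Suppose Min CSP(Γ) has a constant-factor approximation algorithm. We may then enforce any jointly satisfiable set of constraints by giving them sufficiently large weights.

*Adding singleton relations.* Add variables xₐ for a ∈ A, and enforce a copy of the structure Γ on them. Since Γ is a core, any assignment satisfying this copy is an automorphism. After applying its inverse, we may assume xₐ takes the value a.

Replace a constraint "v = a" by another copy of these constraints, with v in place of xₐ and with the weight of the original constraint. Every endomorphism of Γ is bijective, so this copy is satisfied exactly when v takes the value a. Costs change by a bounded factor. Hence Γ*, the language Γ with all singletons added, has a C-approximation algorithm for some constant C.

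Every nonempty subuniverse of a finite power of **A** has a primitive positive definition over Γ* [14]. If no two of its coordinates are always equal, we can remove all equalities from the definition by identifying variables.

*Case 1: (FP) fails.* Let the simple group G act without a fixed point on **B**/θ, where **B** ≤ **A**. The action is faithful. For π ∈ G, put

R_π = {(a,b) ∈ B² : π(a/θ) = b/θ}.

This is a subuniverse of **A**². For π ≠ 1 it has an equality-free definition over Γ*. So does R₁, which is the composition of R_π and R_{π⁻¹}.

Let Γ_G consist of the graphs of all π ∈ G on B/θ. Replace each constraint of a Γ_G-instance by the gadget defining R_π. This increases the optimum by at most a constant factor. Conversely, map the values in B to their θ-classes and the other values arbitrarily. Each fully satisfied gadget then gives a satisfied constraint. So Min CSP(Γ_G) has a constant-factor approximation algorithm.

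However, Γ_G contains equality and has infinite BLP gap. The instance with two variables x, x′ and all constraints x′ = π(x) is unsatisfiable, while uniform distributions give it LP value 0. By the theorem of Ene, Vondrák and Wu quoted in the introduction ([13]; see [11, Theorem 1]), approximating Min CSP(Γ_G) within a constant is NP-hard under the UGC.

*Case 2: (FP) holds and (NU) fails.* We adapt the reduction of [11], avoiding equality. An *n-cube term* is a term that, applied coordinatewise to tuples in {x,y}ⁿ other than (x,…,x), identically gives (x,…,x). A variety with a cube term is congruence modular, and a congruence distributive variety with a cube term has a near-unanimity term [5].

Our variety is SD(∧), by Section 2, and modular SD(∧) lattices are distributive. Hence **A** has no cube term.

Let P be the set of ordered pairs of distinct elements of A. Let **a**,**b** ∈ A^P be the two projections. For n ≥ 3, let Rₙ be the subuniverse generated by {**a**,**b**}ⁿ∖{(**a**,…,**a**)}. As there is no cube term, (**a**,…,**a**) ∉ Rₙ. No two of the n|P| coordinates agree on all the generators. So Rₙ has an equality-free definition over Γ*.

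Given an n-uniform hypergraph, create a block of |P| variables for each vertex. Enforce Rₙ on each hyperedge. Add unit-weight singleton constraints asking each block to equal **a**.

A vertex cover of size s gives an assignment of cost |P|s, by using **b** on the cover and **a** elsewhere. Conversely, the blocks different from **a** form a cover of size at most the cost. We obtain a C|P|-approximation for n-uniform hypergraph vertex cover, for every n. Approximating that problem within any constant smaller than n−1 is NP-hard [12]. Taking n large completes this case, without the UGC.

### Parts 3 and 4

One direction of part 3 is contained in part 1. Conversely, suppose Γ contains equality and has finite gap. By [11], there is a constant c such that, for every n, some distribution on symmetric n-ary polymorphisms has the following property: changing one argument changes the value with probability at most c/n.

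For n > c|A|², a union bound gives a symmetric polymorphism s with s(x,…,x,y) = s(x,…,x) for all x and y. In a core, every polymorphism becomes idempotent after composition with an automorphism. So **A** has a near-unanimity term and symmetric terms of all arities. Theorem 2 gives (FP).

For part 4, condition (FP) is decidable by Theorem 2(b). The existence of a near-unanimity polymorphism of a finite structure is decidable by Barto's theorem [2]. ∎
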